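\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Rigidity of flag varieties]{Rigidity of flag varieties in positive and mixed characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hwang and Mok proved that complex flag varieties of Picard number one, with one exception, cannot degenerate to any other smooth projective variety. This paper studies the same problem over an arbitrary discrete valuation ring.

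Rigidity is proved, with no restriction on the characteristic or on ramification, for all flag varieties of Picard number one other than the orthogonal Grassmannians $\mathrm{OG}(n-1,2n+1)$ and four varieties of types $F_4$ and $G_2$. This covers all irreducible Hermitian symmetric spaces and all simply laced groups. For split generic fibers of simply laced type it is enough that the total space be regular and the special fiber irreducible.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out whether a flag variety of Picard number one can specialize to a different smooth variety when the residue characteristic is positive.

By a flag variety I mean a quotient $X=G/P$ of a split simple group by a smooth parabolic subgroup. It is defined over $\mathbb{Z}$, and it has Picard number one exactly when $P$ is maximal. Grassmannians and quadrics are the basic examples. Demazure showed that $H^1(X,T_X)=0$ in every characteristic~\cite{De77}. Hence in a smooth proper family the fibers isomorphic to $X$ form an open set. The rigidity problem asks whether this set is also closed. In arithmetic terms, it asks whether every good reduction of $X$ is the expected one.

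Over the complex numbers the problem was solved by Hwang and Mok, first for Hermitian symmetric spaces~\cite{HM98} and then in general (see~\cite{Hw97,HM02,HM05}). The answer is positive with a single exception, noticed by Pasquier and Perrin~\cite{PP10}: the orthogonal Grassmannian $\mathrm{OG}(2,7)$ degenerates to a smooth variety which is not homogeneous.

The proof of Hwang and Mok depends on characteristic zero in several places. It uses generic smoothness to see that all lines through a general point of the special fiber are free, and it continues with the integration of distributions and with analytic continuation. These tools fail in positive characteristic, where a smooth Fano variety need not even be separably rationally connected~\cite{WW26}. Projective spaces and quadrics can be treated by numerical characterizations valid in any characteristic~\cite{Fj82,KK00}. For a general Grassmannian I am not aware of any earlier result in positive or mixed characteristic.

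I prove the following. Simple roots are numbered as in Bourbaki.

\begin{theorem}\label{main-1}
Let $X$ be a flag variety of Picard number one which is not one of
\[
\mathrm{OG}(n-1,2n+1)\ (n\geq 3),\qquad G_2/P_2,\qquad F_4/P_2,\qquad F_4/P_3,\qquad F_4/P_4 .
\]
Let $\X$ be a smooth proper scheme over a discrete valuation ring. If the geometric generic fiber of $\X$ is isomorphic to $X$, then so is its geometric special fiber.
\end{theorem}

\begin{corollary}\label{cor-1}
Let $X$ be as in Theorem~\ref{main-1} and let $\X\to S$ be a smooth proper morphism to a connected noetherian scheme. If one geometric fiber is isomorphic to $X$, then $\X$ is isomorphic to $X\times S$ locally in the \'etale topology of $S$.
\end{corollary}

For simply laced groups the special fiber does not have to be assumed smooth.

\begin{theorem}\label{main-2}
Let $X$ be a flag variety of Picard number one of a group of type $A$, $D$ or $E$. Let $A$ be a discrete valuation ring with fraction field $F$, and let $\X$ be a regular scheme, proper and flat over $A$, with generic fiber $X_F$ and irreducible special fiber. Then $\X$ is smooth over $A$ and its geometric special fiber is isomorphic to $X$.
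\end{theorem}

\begin{corollary}\label{cor-2}
Let $f\colon Y\to C$ be a proper morphism with irreducible fibers from a smooth variety onto a smooth curve, over an algebraically closed field. Suppose that the geometric generic fiber is the Grassmannian $\Gr(r,n)$, with $n\neq 2r$. Then $f$ is smooth and every fiber is isomorphic to $\Gr(r,n)$.
\end{corollary}

Some comments on these statements are in order.

Theorem~\ref{main-1} extends the whole of the theorem of~\cite{HM98} to every characteristic, but not the whole of~\cite{HM05}. The excluded series begins with the counterexample $\mathrm{OG}(2,7)$. For the other excluded varieties I do not know the answer in positive characteristic.

Theorem~\ref{main-2} goes beyond the theorem of Hwang and Mok even over $\mathbb{C}$. Its hypotheses on the generic fiber are needed. Over $\mathbb{C}[[t]]$, each of the equations $x_0x_1+x_2x_3+x_4^2=tx_5^2$ and $x_0x_1+x_2x_3=tx_4^2$ defines a regular scheme with irreducible singular special fiber. In the first the generic fiber is a nonsplit form of $\Gr(2,4)$, and in the second it is split but not of simply laced type.

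The idea of following lines and linear spaces into the special fiber is due to Hwang and Mok, who do this at a general point. Here it is done at all points at once, by means of the non-archimedean metric defined by $\X$, and so generic smoothness is never needed. The description of integral models by norms goes back to Goldman--Iwahori~\cite{GI63} and Bruhat--Tits~\cite{BT72}. Recognizing a flag variety from the lines and quadrics that it contains is a classical theme of incidence geometry~\cite{Co77}.

The contents of the remaining sections are as follows.

Section~\ref{sec-prep} collects results on quadrics and on metrics, among them a characterization of the standard metrics on flag varieties.

Section~\ref{sec-setup} explains the method and reduces rigidity to the good reduction of certain quadrics in $X$.

Section~\ref{sec-ade} treats simply laced groups, odd quadrics, Lagrangian Grassmannians and $F_4/P_1$.

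Section~\ref{sec-iso} treats the remaining isotropic Grassmannians. Theorems~\ref{main-1} and~\ref{main-2} and their corollaries are deduced at its end from Theorems~\ref{th-ade} and~\ref{th-iso}.

\section{Notation and terminology.}\label{sec-not}

$K$ denotes an algebraically closed, spherically complete non-archimedean field with $|K^*|=\mathbb{R}_{>0}$. Its valuation ring is $R$ and its residue field is $k$. Every discretely valued field embeds isometrically in such a field.

All norms are ultrametric. A norm on a finite dimensional $K$-vector space has an orthonormal basis, which can be chosen compatible with any given flag. Thus norms correspond to $R$-lattices, and they pass to quotients and exterior powers. One has $\|x_1\wedge\dots\wed x_j\|\leq\prod\|x_i\|$, with equality for orthogonal vectors. Using a basis compatible with a flag one also finds, for $\xi=x_1\wedge\dots\wedge x_{j-1}$, that in $\Lambda^2(\Lambda^j)$
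\begin{equation}\label{eq-det}
\|(\xi\wedge x_j)\wedge(\xi\wedge x_{j+1})\|=\|\xi\|\cdot\|\xi\wedge x_j\wedge x_{j+1}\| .
\end{equation}

A \emph{model} is a flat projective $R$-scheme $\mathcal{Y}$ of finite presentation together with an ample line bundle $\mathcal{M}$. Every $K$-point of $\mathcal{Y}$ extends to a section, which gives a lattice, and hence a norm, in the fiber of $\mathcal{M}^{-1}$ at that point. This collection of norms is the \emph{metric} of the model. I regard it as a homogeneous function $\|\cdot\|$ on the affine cone over $\mathcal{Y}_K$. Every $k$-point of a model lies on a section~\cite[\S 8.3]{Bo14}.

For a quadratic form $q$, put $b(x,y)=q(x+y)-q(x)-q(y)$. A subspace is isotropic if $q$ vanishes on it. The \emph{vertex} of $q$ is the space of isotropic vectors in the kernel of $b$, and the \emph{rank} of $q$ is the codimension of the vertex. If $q$ defines a smooth quadric over $R$, then it is split. Consequently, two lattices on which suitable multiples of $q$ define smooth quadrics differ by a scalar and an element of $\mathrm{Spin}(q)(K)$.

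$G$ is a split simply connected simple group over $\mathbb{Z}$, with maximal torus $T$ and Borel subgroup $B=TU$. Where no confusion is possible, the same letters denote groups of $K$-points. The set of nodes of the Dynkin diagram is $I$. To $i\in I$ correspond the simple root $\alpha_i$, the reflection $s_i$, the fundamental weight $\omega_i$ and the homomorphism $\iota_i\colon \SL_2\to G$. Put $G_i=\iota_i(\SL_2(K))$ and $n_i=\iota_i\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For $J\subset I$, let $G_J$ be generated by the $G_i$, $i\in J$. Writing $i\sim j$ for adjacent nodes and $a_{ij}=-\langle\alpha_j,\alpha_i^\vee\rangle$, we have
\[
2\omega_j-\alpha_j=\sum_{i\sim j}a_{ij}\omega_i .
\]
Let $V_j$ be the Weyl module of highest weight $\omega_j$, let $v_j$ generate its highest weight space over $\mathbb{Z}$, and put $v_j'=n_jv_j$. The plane $\langle v_j,v_j'\rangle$ is $B$-stable and is the standard representation of $G_j$. For standard facts on Weyl modules and Schubert varieties see~\cite{Ja03}.

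A function $f\colon G\to\mathbb{R}_{>0}$ has \emph{weight} $\lambda$ if $f(gy)=|\lambda(y)|f(g)$ for $y\in B$. Invariance always refers to right multiplication. A \emph{metric of type $j$} is a function of weight $\omega_j$ which is $G_i$-invariant for all $i\neq j$. Equivalently, $f(g)=\|gv_j\|$ for a homogeneous function $\|\cdot\|$ on the cone $Gv_j$. The metric is \emph{linear} if $\|\cdot\|$ is a norm on every plane $\langle gv_j,gv_j'\rangle$. In that case define
\[
D_jf(g)=\|gv_j\wedge gv_j'\| .
\]
This function has weight $2\omega_j-\alpha_j$, and it is $G_i$-invariant unless $i\sim j$. Its value at $g$ depends only on the restriction of $f$ to $gG_j$.

A \emph{compatible system} is a family of linear metrics $f_j$ of type $j$, $j\in I$, such that
\begin{equation}\label{eq-comp}
D_jf_j=c_j\prod_{i\sim j}f_i^{a_{ij}}
\end{equation}
for some constants $c_j>0$. The \emph{standard metric} $f_j^0$ is the one defined by the lattice $V_{j,R}$. The standard metrics satisfy~\eqref{eq-comp} with $c_j=1$, because $G(K)=G(R)B(K)$.

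\section{Preliminary results.}\label{sec-prep}

A model with reduced special fiber is determined by its metric. This is well known, and I will use it in the following form.

\begin{proposition}\label{prop-extend}
Let $(\mathcal{Y},\mathcal{M})$ and $(\mathcal{Z},\mathcal{N})$ be models, with $\mathcal{Y}_k$ reduced. Let $\phi\colon\mathcal{Y}_K\to\mathcal{Z}_K$ be a morphism such that $\phi^*\mathcal{N}_K$ is isometric to $\mathcal{M}_K$. Then $\phi$ extends to a morphism $\mathcal{Y}\to\mathcal{Z}$, and $\phi^*\mathcal{N}^d\cong\mathcal{M}^d$ for $d\gg0$.
\end{proposition}

\begin{proof}
For $d\gg0$ the module $H^0(\mathcal{Y},\mathcal{M}^d)$ is free and its reduction is $H^0(\mathcal{Y}_k,\mathcal{M}^d)$. Since $\mathcal{Y}_k$ is reduced, a primitive element of this module is nonzero at some $k$-point, and so it has norm one at some $K$-point. Hence a section of $\mathcal{M}^d_K$ whose norm is everywhere at most one extends to $\mathcal{Y}$.

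Apply this to the pullbacks of sections of $\mathcal{N}^d$ which embed $\mathcal{Z}$ in a projective space. At every $K$-point one of them has norm one, so they generate $\mathcal{M}^d$. The morphism that they define factors through $\mathcal{Z}$ because $\mathcal{Y}$ is flat.
\end{proof}

The next two propositions describe the restriction of the metric of a model to a quadric.

\begin{proposition}\label{prop-cone}
Let $q$ be a quadratic form of rank at least three on a $K$-vector space $E$. Let $\|\cdot\|$ be a homogeneous function on the isotropic vectors, positive away from zero. Suppose that $\|x\|\leq\max\|x_i\|$ whenever $x=x_1+x_2+x_3$ and all four vectors are isotropic. Then $\|\cdot\|$ extends to a norm on $E$ whose unit lattice $\Lambda$ has the following property: the closure of $\{q=0\}$ in $\PP(\Lambda)$ has reduced special fiber.
\end{proposition}

\begin{proof}
First I show that the inequality holds for $x=x_1+\dots+x_l$ with any $l$. Argue by induction, assuming that $l\geq4$ and that $\|x_i\|\leq1$ for all $i$. If $b(x_1,x_2)=0$, then $x_1+x_2$ is isotropic of norm at most one, and the sum can be shortened. Otherwise, rescale $q$ and renumber so that $b(x_1,x_2)=1$ and all $b(x_i,x_j)$ lie in $R$. For $i=3,4$ let
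\[
y_i=x_i-b(x_i,x_2)x_1-b(x_i,x_1)x_2 .
\]
These vectors are $b$-orthogonal to $x_1$ and $x_2$. By Gauss's lemma there are $c_i,d_i\in R$ such that
\[
-q(t_3y_3+t_4y_4)=(c_3t_3+c_4t_4)(d_3t_3+d_4t_4).
\]
Then $z_i=y_i+c_ix_1+d_ix_2$, $i=3,4$, span an isotropic subspace. Since $z_i\in x_i+Rx_1+Rx_2$, the hypothesis gives $\|z_i\|\leq1$ and then $\|z_3+z_4\|\leq 1$. Now $x_1+\dots+x_4$ lies in $(z_3+z_4)+Rx_1+Rx_2$, so again the sum can be shortened.

For $y\in E$ let $\nu(y)$ be the infimum of $\max\|x_i\|$ over all expressions of $y$ as a sum of isotropic vectors $x_i$. This is a seminorm, and it extends $\|\cdot\|$ by the first step. Suppose that $\nu(y)=0$ for some $y\neq0$. The kernel of $\nu$ contains no nonzero isotropic vector, so it equals $Ky$ and $q(y)\neq0$. Write vectors as $x=ty+x'$, with $x'$ in a fixed complement of $Ky$. If $x$ is isotropic, then $t^2q(y)+tb(y,x')+q(x')=0$ shows that $|t|\leq C\nu(x')=C\|x\|$ for a constant $C$. Hence $|t|\leq C\nu(x)$ for all $x\in E$, which is false for $x=y$. Therefore $\nu$ is a norm.

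Finally, scale $q$ to be primitive on $\Lambda$. If the special fiber is not reduced, then $q=\lambda^2+\epsilon q'$, where $\lambda$ is a primitive linear form, $q'$ is integral and $|\epsilon|<1$. Then $|\lambda(x)|\leq|\epsilon|^{1/2}\nu(x)$ for all isotropic $x$, and hence for all $x$. This is impossible for a primitive $\lambda$.
\end{proof}

\begin{proposition}\label{prop-quadric}
Let $(\X,\LL)$ be a model obtained by base change from a discrete valuation ring, and suppose that $\X_K$ is embedded in a projective space by sections of $\LL_K$.
\begin{enumerate}
\item The metric of $\X$ is a norm on the cone over any line in $\X_K$.
\item Let $Q\subset\X_K$ be a quadric of rank at least three, with linear span $\PP(E)$. On the cone over $Q$ the metric is the restriction of a norm on $E$, with unit lattice $\Lambda$, such that the closure $\mathcal{Q}$ of $Q$ in $\PP(\Lambda)$ has reduced special fiber. The inclusion of $Q$ extends to a morphism $\mathcal{Q}\to\X$, which pulls $\LL^d$ back to $\OO(d)$ for $d\gg0$.
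\end{enumerate}
\end{proposition}

\begin{proof}
Let $C\subset\X_K$ be a line or a reduced plane conic. The stack of stable maps to a projective scheme over a noetherian base is proper~\cite{AO01}. Therefore, over a valuation ring $R'$ dominating $R$, the inclusion of $C$ extends to a morphism $\psi\colon\mathcal{C}\to\X$ from a family of nodal curves of genus zero. The special fiber of $\mathcal{C}$ is a tree of projective lines, on each of which $\psi^*\LL$ has nonnegative degree. So $\psi^*\LL$ is globally generated and has no $H^1$ on this fiber, and hence it is globally generated on $\mathcal{C}$.

The sections of $\OO_C(1)$ are linear forms on the span of $C$. It follows that a vector of the cone over $C$ has norm at most one exactly when certain linear forms take values in $R'$ on it. Thus the ultrametric inequality holds for every linear relation among vectors of this cone. This proves (1).

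Now let $x=x_1+x_2+x_3$ be a relation in the cone over $Q$. If the $x_i$ span an isotropic subspace, the inequality follows from (1). If they are independent and their span is not isotropic, all four vectors lie over a reduced conic. In the remaining case they lie on two lines through the origin, and $x$ is the sum of those $x_i$ which lie on one of these lines. So Proposition~\ref{prop-cone} applies, and Proposition~\ref{prop-extend} gives the morphism.
\end{proof}

I will say that $Q$ has \emph{good reduction} if $\mathcal{Q}_k$ has the same rank as $Q$. Bad reduction will be detected by linear subspaces.

\begin{proposition}\label{prop-singular}
Let $q$ be a quadratic form on $k^N$ with nonzero vertex.
\begin{enumerate}
\item If $N=2m+1$, then there is an isotropic subspace of dimension $m+1$.
\item If $N=2m\geq4$, then the variety of isotropic subspaces of dimension $m$ is connected.
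\end{enumerate}
\end{proposition}

\begin{proof}
Let $e\neq0$ lie in the vertex, so that $q$ descends to $k^N/ke$. Statement (1) holds because every form in $2m$ variables has an isotropic subspace of dimension $m$.

For (2), let $W$ be isotropic of dimension $m$. If $e\notin W$, then $W$ can be moved, inside the isotropic space $W+ke$, to a subspace containing $e$. It remains to see that for any form in $2m-1$ variables the variety of isotropic subspaces of dimension $m-1$ is connected. The pairs consisting of a form and such a subspace make up a vector bundle over a Grassmannian. This irreducible variety is proper over the affine space of forms, and the general fiber is an odd orthogonal Grassmannian, which is connected. By Zariski's connectedness theorem every fiber is connected.
\end{proof}

I now turn to metrics on $G$. The following proposition is the step which passes from local to global information. The inequality in its proof is the familiar one for Iwasawa projections (compare~\cite{Ar76}).

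\begin{proposition}\label{prop-standard}
Let $(f_j)$ be a compatible system. Then there is $\gamma\in G(K)$ such that, for every $j$, the function $g\mapsto f_j(\gamma g)$ is a constant multiple of $f_j^0$.
\end{proposition}

\begin{proof}
The Cartan matrix is invertible, so the $f_j$ can be rescaled to make all $c_j=1$. For a weight $\lambda=\sum\lambda_i\omega_i$ put $f_\lambda=\prod f_i^{\lambda_i}$. Define
\[
\delta_i(g)=\frac{\|gv_i\|\cdot\|gv_i'\|}{\|gv_i\wedge gv_i'\|}\geq1,
\]
where the norms are those of $f_i$. By~\eqref{eq-comp}, $f_i(gn_i)=\delta_i(g)f_{\omega_i-\alpha_i}(g)$, while $f_j(gn_i)=f_j(g)$ for $j\neq i$. Hence
\begin{equation}\label{eq-reflect}
f_\lambda(gn_i)=\delta_i(g)^{\langle\lambda,\alpha_i^\vee\rangle}f_{s_i\lambda}(g).
\end{equation}
For $w$ in the Weyl group let $n_w\in G(\mathbb{Z})$ be a representative, and let $w_0$ be the longest element. Call $g$ \emph{unitary} if $f_j(g)=1$ for all $j$, and \emph{adapted} if $g$ and $gn_{w_0}$ are both unitary.

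\begin{claim}\label{claim-exists}
There is an adapted element.
\end{claim}

Write $w_0=s_{i_1}\cdots s_{i_l}$ as a reduced word. Since $|K^*|=\mathbb{R}_{>0}$, there is a unitary $g_0\in T$. Suppose that a unitary $g_{a-1}$ has been found, and put $i=i_a$. The root subgroup of $\alpha_i$ fixes $v_i$ and adds arbitrary multiples of $v_i$ to $v_i'$. So it contains an element $u_a$ with $\delta_i(g_{a-1}u_a)=1$. By~\eqref{eq-reflect}, $g_a=g_{a-1}u_an_i$ is unitary. As the word is reduced, $g_l=g_0u\,n_{i_1}\cdots n_{i_l}$ for some $u\in U$. Then $g_0u$ is adapted.

\begin{claim}\label{claim-stable}
If $g$ is adapted, then so is $g\iota_i(y)$ for all $i\in I$ and $y\in\SL_2(R)$.
\end{claim}

Take any reduced word for $w_0$, and put $g_a=gn_{i_1}\cdots n_{i_a}$ and $\rho=\sum\omega_i$. Repeated use of~\eqref{eq-reflect} gives
\[
f_\rho(g_l)=f_{-\rho}(g)\prod_{a=1}^l\delta_{i_a}(g_{a-1})^{m_a},\qquad
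m_a=\langle\rho,\,s_{i_l}\cdots s_{i_{a+1}}\alpha_{i_a}^\vee\rangle>0 .
\]
Since $f_\rho(g_l)=f_{-\rho}(g)=1$, every factor equals one, and so every $g_a$ is unitary. Each $w$ is given by an initial segment of a reduced word for $w_0$. Hence all the $gn_w$ are unitary, and therefore they are all adapted.

We have also shown that $\delta_i(g)=1$ for every $i$. So $gv_i,gv_i'$ are orthonormal, and $g\iota_i(y)$ is unitary for $y\in\SL_2(R)$. Let $u$ be an $R$-point of the root subgroup of $\alpha_i$. Then $gun_{w_0}=gn_{w_0}u'$, with $u'\in\iota_{i^*}(\SL_2(R))$ and $\alpha_{i^*}=-w_0\alpha_i$. This element is unitary because $gn_{w_0}$ is adapted. Thus $gu$ is adapted. The elements $u$ and $n_i$ generate $\iota_i(\SL_2(R))$, and the claim follows.

\smallskip
Let $\gamma$ be adapted and let $H\subset G(R)$ be generated by the groups $\iota_i(\SL_2(R))$. By the Iwasawa decomposition of $\SL_2(K)$, the set $HB$ is stable under right multiplication by every $G_i$, so it is all of $G$. For $h\in H$ and $y\in B$, Claim~\ref{claim-stable} gives $f_j(\gamma hy)=|\omega_j(y)|=f_j^0(hy)$.
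\end{proof}

The last two results will be used to construct a compatible system from one of its members. The first deals with a simple edge of the Dynkin diagram and the second with branching.

\begin{proposition}\label{prop-edge}
Let $i,j$ be joined by a simple edge. Let $f_i$ be a linear metric of type $i$, and let $f_j$ be a metric of type $j$ such that $D_if_i/f_j$ is $G_{\{i,j\}}$-invariant. Then $f_j$ is linear and $D_jf_j/f_i$ is $G_{\{i,j\}}$-invariant.
\end{proposition}

\begin{proof}
The orbit of $v_i$ under $G_{\{i,j\}}=\SL_3(K)$ consists of the nonzero vectors of a standard representation $K^3$, with $v_i=e_1$ and $v_i'=e_2$. Fix $g\in G$. Since $f_i$ is linear, $ye_1\mapsto f_i(gy)$ defines a norm on $K^3$. By assumption $f_j(gy)=c\|ye_1\wedge ye_2\|$, with $c$ independent of $y\in\SL_3(K)$. Hence $f_j$ is linear, and~\eqref{eq-det} gives
\[
D_jf_j(gy)=c^2\,\|e_1\wedge e_2\wedge e_3\|\,f_i(gy).\qedhere
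\]
\end{proof}

\begin{proposition}\label{prop-split}
Let $C\subset I$ be a nonempty set of pairwise nonadjacent nodes. Let $\Phi$ be a function of weight $\sum_{j\in C}\omega_j$ which is $G_i$-invariant for $i\notin C$. Suppose that for all distinct $j,j'\in C$
\begin{equation}\label{eq-mult}
\Phi(gyy')\Phi(g)=\Phi(gy)\Phi(gy'),\qquad g\in G,\ y\in G_j,\ y'\in G_{j'} .
\end{equation}
Then $\Phi=\prod_{j\in C}f_j$, where $f_j$ is a metric of type $j$.
\end{proposition}

\begin{proof}
The function $\varphi=\log(\Phi/\prod_{j\in C}f_j^0)$ is defined on $G/B$, the set of chambers of the spherical building of $G$. Fix $j\in C$. For $i$-adjacent chambers $c,c'$, put $\theta(c,c')=\varphi(c')-\varphi(c)$ if $i=j$, and $\theta(c,c')=0$ otherwise.

On each residue of rank two, $\theta$ is the coboundary of a function. If $j$ is not in the type of the residue, take zero. If the type is $\{j,i\}$ with $i\notin C$, take $\varphi$. If it is $\{j,j'\}$ with $j'\in C$, then by~\eqref{eq-mult} one may take $gyy'B\mapsto\varphi(gy)$.

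Every closed gallery in a building can be contracted by moves inside residues of rank two~\cite[Theorem 4.3]{Ro89}. Hence $\theta$ is the coboundary of a function $\varphi_j$ on $G/B$. The difference $\varphi-\sum\varphi_j$ takes equal values on adjacent chambers, so it is constant. Absorb the constant in one of the $\varphi_j$ and put $f_j=e^{\varphi_j}f_j^0$.
\end{proof}

\section{Set up and method of proof.}\label{sec-setup}

From now on $X=G/P_o$, where $P_o$ is the maximal parabolic subgroup of a node $o\in I$. Let $A$ be a discrete valuation ring with fraction field $F$. Let $\X$ be a regular scheme, proper and flat over $A$, with generic fiber $X_F$ and irreducible special fiber. This is the setting of Theorem~\ref{main-2}. It is also that of Theorem~\ref{main-1}, after $A$ is replaced by a discrete valuation ring which dominates it in a finite extension of $F$.

Since $X_F$ has a rational point, $\X$ has a section, which lies in the smooth locus because $\X$ is regular. So the special fiber is generically smooth. As it is a Cartier divisor in $\X$, it is geometrically reduced. It is a principal prime divisor, and therefore $\mathrm{Pic}(\X)=\mathrm{Pic}(X_F)=\mathbb{Z}$. Let $\LL$ extend the ample generator $\OO_X(1)$. The complement of any nonempty affine open subset of $\X$ is the zero set of a section of a positive power of $\LL$. Hence $\LL$ is ample.

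Embed $F$ in a field $K$ as in Section~\ref{sec-not}. The model $(\X_R,\LL)$ defines a metric on the cone over $X_K$, that is, a metric $f_o$ of type $o$. It is linear by Proposition~\ref{prop-quadric}(1). The proof now has two parts.
\begin{enumerate}
\item Show that certain quadrics in $X_K$ have good reduction. Otherwise Proposition~\ref{prop-singular} produces linear spaces in the special fiber with impossible intersection numbers.
\item Use these quadrics to extend $f_o$, one node at a time, to a compatible system. Then $f_o$ is standard by Proposition~\ref{prop-standard}, and $\X_R\cong X_R$ by Proposition~\ref{prop-extend}.
\end{enumerate}

For quadrics of even rank the first part is the following.

\begin{proposition}\label{prop-even}
Let $Q\subset X_K$ be a quadric of even rank at least four. Suppose that two distinct Schubert varieties $X_w$, $X_{w'}$ are maximal linear subspaces of $Q$. Then $gQ$ has good reduction for every $g\in G$.
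\end{proposition}

\begin{proof}
The opposite Schubert variety $X^w$ meets $X_w$ transversally in one point, and it does not meet $X_{w'}$, because $\dim X_w=\dim X_{w'}$. Extend $\OO_{X^w}$ to a coherent sheaf $\mathcal{F}$ on $\X$. Since $\X$ is regular, $\mathcal{F}$ is a perfect complex. For a projective space $\Pi$ mapping to $\X$, let $\chi(\Pi)$ be the Euler characteristic of the derived pullback of $\mathcal{F}$. It is locally constant in families. As $G$ is connected, $\chi(gX_w)=1$ and $\chi(gX_{w'})=0$.

Let $\mathcal{Q}\to\X_R$ be the morphism associated to $gQ$ by Proposition~\ref{prop-quadric}. The closures of $gX_w$ and $gX_{w'}$ in $\mathcal{Q}$ are projective spaces over $R$. Their special fibers $\Pi,\Pi'$ therefore satisfy $\chi(\Pi)=1$ and $\chi(\Pi')=0$. Suppose that $gQ$ has bad reduction. Divide the lattice $\Lambda$ by its intersection with the vertex of $gQ$, and apply Proposition~\ref{prop-singular}(2) to the reduction of the quotient. It shows that $\Pi$ and $\Pi'$ belong to a connected family of linear subspaces of $\mathcal{Q}_k$, a contradiction.
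\end{proof}

For the second part, view the Dynkin diagram as a tree with root $o$, and denote the parent of a node $j\neq o$ by $j^-$. Consider the following condition.
\begin{itemize}
\item[$(*)$] A multiple edge, if there is one, is a double edge from a long node to its only child.
\end{itemize}
Call $J\subset I$ \emph{admissible} if it consists of the path from $o$ to a node $j$, together with either two children of $j$, or a child joined to $j$ by a double edge. Put $Q_J=G_J\cdot[v_o]\subset X_K$, and let $m=|J|$.

In the first case $J$ has type $D_m$, where $D_3=A_3$, and $Q_J$ is a smooth quadric of dimension $2m-2$. In the second case $J$ has type $B_m$ and $Q_J$ is a smooth quadric of dimension $2m-1$. In both cases $Q_J$ is a smooth quadric over $\mathbb{Z}$, and $G_J$ acts on its span as the spin group.

\begin{proposition}\label{prop-criterion}
Assume $(*)$. Suppose that $gQ_J$ has good reduction for every $g\in G$ and every admissible $J$ of type $B$. Then $\X_R\cong X_R$.
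\end{proposition}

\begin{proof}
Let $J$ be admissible of type $D$. Omitting one or the other of the two children from $J$ gives two distinct Schubert varieties which are maximal linear subspaces of $Q_J$. So by Proposition~\ref{prop-even}, $gQ_J$ has good reduction for every admissible $J$.

By the remark on smooth quadrics in Section~\ref{sec-not}, every left coset of $G_J$ then contains an element $g$ such that
\begin{equation}\label{eq-local}
f_o(gy)=c\,f_o^0(y)\qquad\text{for all } y\in G_J,
\end{equation}
with $c$ independent of $y$.

I will construct linear metrics $f_j$ by induction on the distance from $o$. Put $\Phi_o=D_of_o$, and $\Phi_j=D_jf_j/f_{j^-}$ for $j\neq o$. The inductive assertion is that $\Phi_j$ is $G_i$-invariant unless $i$ is a child of $j$. This holds for $j=o$. By $(*)$, the weight of $\Phi_j$ is $\sum a_{ij}\omega_i$, summed over the children of $j$.

Suppose that $f_j$ has been constructed and that~\eqref{eq-comp} holds at all ancestors of $j$. Let $J$ be an admissible set whose path ends at $j$, and let $g$ be as in~\eqref{eq-local}. Metrics of type $i\notin J$ are constant on $gG_J$. Therefore~\eqref{eq-local} and~\eqref{eq-comp} show, successively along the path, that $f_i(gy)$ is a constant multiple of $f_i^0(y)$ for each node $i$ of the path. Hence
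\begin{equation}\label{eq-local-2}
\Phi_j(gy)=c'\prod_{i\in J,\ i^-=j}f_i^0(y)^{a_{ij}}\qquad\text{for all } y\in G_J .
\end{equation}
There are three cases.

\textbf{Case 1.} The node $j$ has no children. Then $\Phi_j$ is invariant under every $G_i$, so it is constant. This is~\eqref{eq-comp} at $j$.

\textbf{Case 2.} The node $j$ has children, all joined to it by simple edges. By~\eqref{eq-local-2}, $\Phi_j$ satisfies~\eqref{eq-mult} for any two of them. Proposition~\ref{prop-split} writes $\Phi_j$ as a product of metrics $f_i$, one for each child $i$. This is~\eqref{eq-comp} at $j$. Moreover, $D_jf_j/f_i$ is a product of metrics whose types are different from $i$ and $j$. By Proposition~\ref{prop-edge}, $f_i$ is linear and $\Phi_i$ is $G_j$-invariant. The other invariance properties of $\Phi_i$ follow from its definition.

\textbf{Case 3.} The only child $i$ of $j$ is joined to it by a double edge. Put $f_i=\Phi_j^{1/2}$, so that~\eqref{eq-comp} holds at $j$. Each coset of $G_J$ has a representative $g$ for which $f_i(gy)$ and $f_j(gy)$ are multiples of $f_i^0(y)$ and $f_j^0(y)$. Since the standard system is compatible, $f_i$ is linear and $\Phi_i$ is $G_J$-invariant.

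\smallskip
Thus $f_o$ belongs to a compatible system. By Proposition~\ref{prop-standard}, some $\gamma\in G(K)$ carries the metric of $X_R$ to a multiple of the metric of $\X_R$. The multiple can be removed by rescaling the isomorphism of line bundles. Both models have reduced special fiber, so $\gamma$ and $\gamma^{-1}$ extend over $R$ by Proposition~\ref{prop-extend}.
\end{proof}

\section{Simply laced groups and Hermitian symmetric spaces.}\label{sec-ade}

Keep the notation of Section~\ref{sec-setup}. This section proves the following.

\begin{theorem}\label{th-ade}
There is an isomorphism $\X_R\cong X_R$ in each of the following cases.
\begin{enumerate}
\item $G$ is simply laced.
\item $\X$ is smooth over $A$, and $X$ is $B_n/P_1$, $C_n/P_n$ or $F_4/P_1$, where $n\geq 2$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Case 1.} Suppose that $G$ is simply laced. There is no admissible set of type $B$, and Proposition~\ref{prop-criterion} applies directly.

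\textbf{Case 2.} Suppose that $\X$ and $X$ are as in (2). The diagram is a chain which starts at $o$. Number its nodes $1,2,\dots$ from $o$, and let $m$ be the first short node. Thus $m=n,2,3$ respectively. Condition $(*)$ holds, and the only admissible set is $J=\{1,\dots,m\}$.

Let $h=c_1(\OO_X(1))$. In each codimension $l\leq m$ there is exactly one Schubert class $\sigma_l$, that of $s_l\cdots s_1$. Chevalley's formula gives
\[
h\cdot\sigma_{l-1}=\langle s_{l-1}\cdots s_1\omega_1,\alpha_l^\vee\rangle\,\sigma_l .
\]
The coefficient is $1$ for $l<m$ and $2$ for $l=m$. Hence $h^m=2\sigma_m$. Since $\X$ is smooth, specialization is a homomorphism of Chow rings compatible with Chern classes~\cite[\S 20.3]{Fu98}. So $c_1(\LL)^m$ is divisible by two in the Chow ring of $\X_k$.

Suppose that some $gQ_J$ has bad reduction. By Propositions~\ref{prop-quadric} and~\ref{prop-singular}(1), there is a morphism $\PP^m_k\to\X_k$ which pulls $\LL$ back to $\OO(1)$. Then $c_1(\LL)^m$ has degree one on $\PP^m_k$, which is impossible. The theorem now follows from Proposition~\ref{prop-criterion}.
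\end{proof}

\section{Isotropic Grassmannians.}\label{sec-iso}

Keep the notation of Section~\ref{sec-setup}. The cases still missing from Theorem~\ref{main-1} are covered by the next result.

\begin{theorem}\label{th-iso}
Suppose that $\X$ is smooth over $A$, and that $X$ is either $B_n/P_r=\mathrm{OG}(r,2n+1)$ with $2\leq r\leq n-2$, or $C_n/P_r=\mathrm{IG}(r,2n)$ with $2\leq r\leq n-1$. Then $\X_R\cong X_R$.
\end{theorem}

\begin{proof}
Let $V$ be the orthogonal or symplectic space on which $G$ acts. Choose a basis $e_1,e_2,\dots$ of weight vectors whose flag is fixed by $B$. The cone over $X_K$ consists of the Pl\"ucker vectors of isotropic $r$-dimensional subspaces, and $v_j=e_1\wedge\dots\wedge e_j$ for $j\leq r$. I first show that the metric $f_r$ of $\X$ comes from a norm on $V$.

\begin{claim}\label{claim-f1}
There is a homogeneous function on the isotropic vectors of $V$ which is a norm on every isotropic subspace, and whose $r$-th exterior power is $f_r$.
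\end{claim}

Let $\xi=e_1\wedge\dots\wedge e_{r-2}$ and
\[
E=Kv_r\oplus\bigl(\xi\wedge\langle e_{r-1},e_r\rangle\wedge\langle e_{r+1},e_{r+2}\rangle\bigr).
\]
The group $G_{r-1}\times G_{r+1}$ fixes $v_r$ and acts on $E/Kv_r=K^2\otimes K^2$ in the usual way. The intersection $Q=X_K\cap\PP(E)$ is the quadric of rank four defined by the determinant on $K^2\otimes K^2$. It contains the two $B$-stable planes given by $e_{r-1}\otimes K^2$ and $K^2\otimes e_{r+1}$. By Proposition~\ref{prop-even}, every $gQ$ has good reduction. This means that the quotient norm on $gE/Kgv_r$ is a tensor product of two norms on $K^2$.

For $y\in G_{r-1}$ and $y'\in G_{r+1}$, the number $D_rf_r(gyy')$ is $f_r(g)$ times the quotient norm of $g(ye_{r-1}\otimes y'e_{r+1})$. So $D_rf_r$ satisfies~\eqref{eq-mult}, and Proposition~\ref{prop-split} gives $D_rf_r=f_{r-1}f_{r+1}$. Now put $f_{j-1}=D_jf_j/f_{j+1}$ for $j=r-1,\dots,1$. Proposition~\ref{prop-edge} shows successively that $f_{r-1},\dots,f_1$ are linear metrics and that $f_0$ is constant.

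The metric $f_1$ is a norm on every isotropic subspace of $V$. By~\eqref{eq-det}, its exterior powers satisfy the same recursion $D_jf_j=f_{j-1}f_{j+1}$. Hence $f_r$ is a constant multiple of the $r$-th exterior power of $f_1$. Rescaling $f_1$ proves the claim.

\begin{claim}\label{claim-norm}
The function of Claim~\ref{claim-f1} extends to a norm on $V$.
\end{claim}

Let $u=\sum u_i\neq 0$ be a relation among isotropic vectors, with two terms in the symplectic case and three in the orthogonal case. The vectors perpendicular to all the $u_i$ form a space of dimension at least $2n-2$. It contains an isotropic subspace $M$ of dimension $n-1\geq r$.

The space $M+Ku$ is isotropic, and so it is normed. It has a hyperplane which is orthogonal to $u$ for this norm, and this hyperplane meets $M$ in dimension at least $r-1$. Let $\eta$ be the Pl\"ucker vector of an $(r-1)$-dimensional subspace of the intersection. The vectors $u\wedge\eta$ and $u_i\wedge\eta$ lie over a linear space in $X_K$ in the symplectic case, and over a smooth quadric in $X_K$ in the orthogonal case. By Proposition~\ref{prop-quadric},
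\[
\|u\|\cdot\|\eta\|=\|u\wedge\eta\|\leq\max\|u_i\wedge\eta\|\leq\max\|u_i\|\cdot\|\eta\| .
\]
In the symplectic case every vector is isotropic and the claim is proved. In the orthogonal case it follows from Proposition~\ref{prop-cone}.

\smallskip
We have found a basis of $V$ for which the metric of $\X$ is the maximum of the absolute values of the Pl\"ucker coordinates. A power of this metric is the maximum of the absolute values of finitely many polynomials over $F$, namely generators of a power of $\LL$. So the existence of such a basis is a first order statement with parameters in $F$. The theory of algebraically closed nontrivially valued fields is model complete~\cite{Rb56}. Hence the basis can be chosen over a finite extension of $F$, and we may assume that it is defined over $F$.

Let $V_A$ be the lattice that it spans. By Proposition~\ref{prop-extend} and descent, the inclusion of $X_F$ extends to a morphism
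\[
\phi\colon\X\longrightarrow\Gr(r,V_A).
\]
It pulls the Pl\"ucker line bundle back to $\LL$, so it is finite. Let $\mathcal{S}$ and $\mathcal{T}$ be the pullbacks of the tautological subbundle and quotient bundle.

\textbf{Case 1.} Suppose that $V$ is orthogonal. Condition $(*)$ holds because $r\leq n-2$. The only admissible set of type $B$ is $J=\{r,\dots,n\}$. Put $m=n-r+1$. A translate of $Q_J$ consists of the isotropic subspaces which contain a fixed isotropic subspace of dimension $r-1$.

The class $c_m(\mathcal{T})$ is divisible by two on $X_F$. Indeed, the bundle of lines in $\mathcal{S}$ maps to the quadric in $\PP(V)$, and $c_m(\mathcal{T})$ is the pushforward to $X_F$ of the $n$-th power of the hyperplane class. On a split quadric of dimension $2n-1$ this power is twice the class of a linear space. By specialization, $c_m(\mathcal{T})$ is divisible by two on $\X_k$.

Suppose that a translate of $Q_J$ has bad reduction. On the quadric $\mathcal{Q}$ of Proposition~\ref{prop-quadric}, the bundle $\mathcal{S}$ has a trivial subbundle of rank $r-1$, with quotient $\LL^{-1}$. By Proposition~\ref{prop-singular}(1), $\mathcal{Q}_k$ contains a linear $\PP^m$. There $c(\mathcal{T})=(1-h)^{-1}$, where $h$ is the hyperplane class, and so $c_m(\mathcal{T})$ has degree one. This is a contradiction, and Proposition~\ref{prop-criterion} gives $\X_R\cong X_R$.

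\textbf{Case 2.} Suppose that $V$ is symplectic. Scale the symplectic form $\omega$ to be primitive on $V_A$. Let $N\subsetneq V_k$ be the kernel of its reduction, and let $\dim V_k/N=2n'$. The set $\Sigma=\phi(\X_k)$ is irreducible, and its points are the reductions of the isotropic $r$-dimensional subspaces of $V_K$. Every vector of $V_k$ lies in a member of $\Sigma$. No nonzero vector lies in all of them, because $\Sigma$ contains all $r$-dimensional subspaces of the reduction of a Lagrangian subspace, and $r<n$.

\begin{claim}\label{claim-generic}
A general $S\in\Sigma$ satisfies $S\cap N=0$. In particular $n'\geq r$.
\end{claim}

Suppose not. A general $S$ is not contained in $N$, since $N\neq V_k$. So the kernel $\mathcal{S}'$ and the image $\mathcal{S}''$ of the map $\mathcal{S}\to(V_k/N)\otimes\OO_{\X_k}$ both have positive rank. The duals of their determinants are effective, and their product is $\LL$.

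By smooth proper base change $b_2(\X_k)=1$. Also, $\X_k$ contains a curve of degree one, the limit of a line. So the group of divisors on $\X_k$ modulo numerical equivalence is generated by $\LL$. Therefore one of the two determinants is trivial. Then either $S\cap N$ or $S+N$ is the same for all general $S$. In the first case a nonzero vector lies in every member of $\Sigma$. In the second case all members of $\Sigma$ lie in the subspace $S+N$, which is isotropic and hence proper. Both are impossible, and the claim is proved.

\smallskip
Let $Z\subset\Gr(r,V_A)$ be the subscheme defined by the vanishing of $\omega$. It is locally given by $\binom r2$ equations. Stratify $Z_k$ by $j=\dim(S\cap N)$. The $j$-th stratum, if nonempty, has dimension
\[
r(\dim N-j)+\dim\mathrm{IG}(r-j,2n')=\dim X-2j(n'-r)-j^2-\frac{j(j+1)}{2}.
\]
Thus $Z_k$ has the expected dimension, and the strata with $j>0$ have codimension at least two. The differential of the equations at $S$ is the map
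\[
\mathrm{Hom}(S,V_k/S)\longrightarrow\Lambda^2S^*,\qquad \psi\longmapsto\omega(\psi\,\cdot,\cdot)+\omega(\cdot,\psi\,\cdot).
\]
It is surjective when $j=0$. It is not surjective when $j\geq2$, since its image vanishes on $\Lambda^2(S\cap N)$.

Hence $Z$ is a local complete intersection, flat over $A$ and regular in codimension one. So it is normal, and the finite birational morphism $\X\to Z$ is an isomorphism. If $N\neq0$, then $\dim N\geq2$ and there are points with $j\geq2$, at which $Z_k$ is singular. Since $\X$ is smooth, $N=0$. Therefore $\omega$ is unimodular on $V_A$, and $\X\cong Z\cong X_A$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main-1} and~\ref{main-2}]
An isomorphism $\X_R\cong X_R$ shows that $\X$ is smooth over $A$ and that its geometric special fiber is $X$. So Theorem~\ref{main-2} is Theorem~\ref{th-ade}(1).

Over $\mathbb{Z}$ there are isomorphisms $B_n/P_n\cong D_{n+1}/P_{n+1}$, $C_n/P_1\cong\PP^{2n-1}$ and $G_2/P_1\cong B_3/P_1$~\cite{De77}. With these, Theorems~\ref{th-ade} and~\ref{th-iso} cover every $X$ allowed in Theorem~\ref{main-1}.
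\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-1} and~\ref{cor-2}]
Let $S^\circ\subset S$ be the set of points with geometric fiber $X$. Near such a point the relative anticanonical bundle is ample, so the isomorphisms from $X\times S$ to $\X$ form a scheme of finite type. It is smooth over $S$ because $H^1(X,T_X)=0$~\cite{De77}. Hence $S^\circ$ is open and $\X$ is \'etale locally trivial over it. By Theorem~\ref{main-1}, $S^\circ$ is stable under specialization, so it is also closed. This proves Corollary~\ref{cor-1}.

For $n\neq2r$ the automorphism group scheme of $\Gr(r,n)$ is $\mathrm{PGL}_n$~\cite{De77}. By Tsen's theorem the generic fiber in Corollary~\ref{cor-2} is therefore the split Grassmannian. Theorem~\ref{main-2} now applies over each local ring of $C$.
\end{proof}

\end{document}
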